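\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}^{n-1}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Inverse scattering by a smooth connected obstacle: uniqueness with a single incident wave of high frequency}
\author{Claude}
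\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a sound-soft obstacle in $\R^n$, $n\ge2$, is determined by the field that it scatters
from one plane wave or one point source at one wave number. Recent counterexamples use several
components or corners, and leave the question open for smooth connected obstacles. We prove that
uniqueness holds at every sufficiently large wave number in any $C^\infty$-compact family of connected
nontrapping obstacles. This covers convex and star-shaped obstacles. The threshold does not depend on
the incident direction, and the two obstacles are not assumed to be close to each other. When trapping
is allowed, we show that two different obstacles can give the same data only if the total field is
exponentially large in the wave number. The proof combines an energy flux identity in the region between
the obstacles with a rigidity theorem, valid at all wave numbers, which says that two such obstacles
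coincide as soon as they share one visible piece of boundary.
\end{abstract}

\section{Introduction}\label{sec1}

We consider the determination of a sound-soft obstacle from the field that it scatters when it is
illuminated by one time-harmonic wave. In sonar, radar and the detection of buried objects only a few
illuminations are available, whereas the general uniqueness theorems need infinitely many.
For example, Lu and Zhang \cite{LuZ} identified a rough interface and an obstacle beneath it from point
sources that fill a line segment. Their proof, like that of Kirsch and Kress \cite{KK}, lets a source
approach the unknown boundary, and this is impossible when only one source is given. The question whether one wave
at one wave number suffices is known as Schiffer's problem (see \cite[Section 5.1]{CK}).
We study it in its classical setting, a homogeneous background.

Positive answers are known under several kinds of hypotheses. Colton and Sleeman \cite{CS} proved
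uniqueness for obstacles that are small compared with the wavelength (see also \cite{Gin}), and Stefanov
and Uhlmann \cite{SU} for obstacles that are close to each other. One wave also determines balls
\cite{Liu}, polyhedra \cite{AR,CY,LZou} and obstacles with nowhere analytic boundaries \cite{HNS}, within
the respective classes. At high frequency, Majda \cite{Majda} recovered convex geometry from the
asymptotics of the scattering amplitude, which uses wave numbers tending to infinity.

Very recently the general answer was found to be negative. Obstacles with several components and the
same far-field pattern are constructed in \cite{N1,N2}, and \cite{N2} leaves open the case of a single
connected obstacle. Diao, Liu and Tao \cite{DLT} gave examples homeomorphic to a ball in every dimension.
These have reentrant corners and differ only in the depth of a cavity. For impedance obstacles \cite{DLT}
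and for penetrable ones \cite{N3}, even smoothness and strict convexity do not restore uniqueness.
What remains is the case of a smooth connected sound-soft obstacle. As far as we know, it has been open
for obstacles that are large compared with the wavelength, even if they are analytic and strictly convex.

We settle this case at high frequency for nontrapping obstacles. Let $\K$ be a family of smooth connected
obstacles in $\R^n$ which is compact in the $C^\infty$ topology. We prove that there are $k_0,\eps>0$ with the
following properties, for every wave number $k\ge k_0$ and every incident direction.
\begin{itemize}
\item[(i)] If the members of $\K$ are nontrapping, in the sense that they admit an escape function, then one
far-field pattern determines the obstacle in $\K$ (Theorem \ref{thm5_2}). This applies to all star-shaped
obstacles that satisfy given bounds (Corollary \ref{cor5_3}).
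\item[(ii)] In general, two different members of $\K$ can have the same far-field pattern only if one of the
total fields has local $L^2$ norm greater than $e^{\eps k}$ (Theorem \ref{thm5_1}).
\end{itemize}
The same holds for one point source, and for near-field data on a line segment or a flat patch.
The range of wave numbers between the Colton--Sleeman bound and $k_0$ is not covered, nor is the resonant
case in (ii). The constant $k_0$ is obtained by compactness and is not explicit.

Geometric optics alone does not give these results. A nonconvex body can imitate another one by multiple
reflection, and can even be invisible from one direction \cite{AP}. Moreover, at a fixed wave number the
phase locates a reflector only up to whole wavelengths of path length. Our argument has three parts.
First, we consider a thin slab along a supporting hyperplane that is parallel to the incident rays.
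There every ray moves outwards or parallel to the hyperplane. On the other hand, as in Schiffer's
argument, the field between the two obstacles is a Dirichlet eigenfunction, so it carries no net energy across the slab.
This forces the two boundaries to approach a common illuminated point of positive curvature. Second, near that point the
reflected wave has the same modulus as the incident wave on only one surface, because its rays diverge.
This removes the phase ambiguity and shows that the boundaries share an open piece.
Third, smooth connected obstacles with the same data cannot share a visible open piece unless they are equal
(Theorem \ref{thm4_2}). The last statement holds at every wave number, and the examples of \cite{DLT,N1}
show that it needs both smoothness and connectedness.

In Section \ref{sec2} we formulate the direct problem and prove an a priori estimate near the convex hull.
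Section \ref{sec3} describes the total field at large wave numbers. These two sections adapt known tools,
credited where they are used, to obstacles that vary with the wave number. Section \ref{sec4} treats obstacles with a common
piece of boundary, and Section \ref{sec5} contains the uniqueness theorems.

\section{The direct problem and an a priori estimate}\label{sec2}

Let $n\ge2$. We write $B_\rho(x_0)$ for the open ball with centre $x_0$ and radius $\rho$, and $B_\rho=B_\rho(0)$.
An {\em obstacle} is the bounded open set $D\subset\R^n$ enclosed by a compact connected $C^\infty$
hypersurface. Its exterior $\Om=\R^n\setminus\ov D$ is connected, and $\nu$ denotes the unit normal on
$\pa D$ pointing into $\Om$. We write $D^l\to D$ if $D^l=\Xi^l(D)$ for diffeomorphisms $\Xi^l$ of $\R^n$ that tend
to the identity in $C^\infty$. A family $\K$ of obstacles is {\em compact} if each sequence in $\K$ has a
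subsequence converging to a member of $\K$.

We fix a compact family $\K$, radii $R_0<R$ such that $\ov D\subset B_{R_0}$ for all $D\in\K$, and a compact
set $Z\subset\R^n\setminus\ov{B_R}$. Let $\Phi_k$ be the radiating fundamental solution, so that
$(\Delta+k^2)\Phi_k(\cdot,z)=-\delta_z$. An {\em incident wave} is one of the functions
\begin{equation}\label{eq2_1}
u^i(x)=e^{ikd\cdot x},\quad d\in\Sph,\qquad\text{or}\qquad u^i(x)=k^{(3-n)/2}\Phi_k(x,z),\quad z\in Z.
\end{equation}
We write $u^i=a^-e^{ik\phi^-}$ with $\phi^-=d\cdot x$ or $\phi^-=|x-z|$. As $k\to\infty$, the amplitude $a^-$ converges
in $C^\infty$, away from $z$, to $1$ or to a nonzero multiple of $|x-z|^{-(n-1)/2}$. Conditions on $z$ are to be
ignored for a plane wave.

\medskip
{\bf Scattering problem (SP):} Find $u^s$ such that the total field $u=u^i+u^s$ vanishes on $\pa D$,
\[
\Delta u^s+k^2u^s=0\quad\text{in }\Om,\qquad
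|x|^{(n-1)/2}\big(\pa_{|x|}u^s-iku^s\big)\to0\quad\text{as }|x|\to\infty .
\]

This problem has a unique solution, which is smooth up to $\pa D$. Its far-field pattern $u^\infty$ is defined by
$u^s(x)=|x|^{-(n-1)/2}e^{ik|x|}(u^\infty(x/|x|)+o(1))$; see \cite{CK}. We always extend the total field by
zero to $D$, and we put
\[
\cN(u)=\|u\|_{L^2(B_R)}.
\]

Constants denoted by $C$ or $c$ are independent of $k\ge1$, of $D\in\K$ and of the incident wave.
We use two standard estimates. First, let $v$ solve the Helmholtz equation in $\Om\cap S$, where $S$ is open,
and vanish on $\pa D\cap S$. Then, for $S'\Subset S$ and every $m$,
\begin{equation}\label{eq2_2}
\|v\|_{H^m(\Om\cap S')}\le Ck^m\|v\|_{L^2(\Om\cap S)}.
\end{equation}
Second, let $\rho>R_0$, and let the smooth function $\zeta$ vanish near $\ov{B_{R_0}}$ and equal $1$ near $\R^n\setminus B_\rho$. Then
\begin{equation}\label{eq2_3}
\zeta(x)u^s(x)=-\int\Phi_k(x,y)\,[\Delta,\zeta]u^s(y)\dd y .
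\end{equation}
The free resolvent has norm $O(1/k)$ between $L^2$ spaces on bounded sets. Hence \eqref{eq2_2} and \eqref{eq2_3} give
\begin{equation}\label{eq2_4}
\|u^s\|_{L^2(B_{\rho'}\setminus B_\rho)}\le C\|u^s\|_{L^2(B_\rho\setminus B_{R_0})},\qquad R_0<\rho<\rho'.
\end{equation}
In particular, the $L^2$ norm of $u^s$ on any fixed bounded part of $\Om$ is at most $C(1+\cN(u))$.

The next lemma shows that a large field in a cavity has little effect near the convex hull. It combines
the multiplier of Morawetz and Ludwig \cite{ML} with a radial weight of the kind used in \cite{Burq98,CV}.

\begin{lemma}\label{lem2_1}
Let $B=B_\rho(x_0)$, let $Q$ be a compact set disjoint from $\ov B$, and let $\delta_0>0$. There are
$C,c>0$ such that
\[
\|u^s\|_{L^2(\Om\cap Q)}\le C\big(1+e^{-ck}\cN(u)\big)
\]
whenever $(x-x_0)\cdot\nu\ge0$ on $\pa D\setminus B$ and $\operatorname{dist}(z,B)\ge\delta_0$.
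\end{lemma}

\begin{proof}
Put $r=|x-x_0|$ and choose $0<\delta<\delta_0/4$ such that $r>\rho+3\delta$ on $Q$. Let $\zeta$ be a smooth function
that vanishes on $B_R$ and for $r\le\rho+3\delta$. For a plane wave we take $\zeta=1$ near infinity. For a point source
we take a fixed bump function, translated so that $\zeta=1$ near $z$. Then $v=u^s+(1-\zeta)u^i$ is radiating,
vanishes on $\pa D$, and satisfies
\[
(\Delta+k^2)v=g:=-[\Delta,\zeta]u^i,\qquad \|g\|_{L^2}\le Ck .
\]
Fix $r_1>\rho+3\delta$ such that $B_{r_1}(x_0)$ contains $Q$, $\ov{B_R}$ and $\supp g$.

Let $\chi(r)$ be smooth, equal to $0$ for $r\le\rho$ and to $1$ for $r\ge\rho+\delta$. Let $\gamma_0(r)$ be smooth and
nondecreasing, equal to $-1$ for $r\le\rho+\delta$ and to $0$ for $r\ge\rho+2\delta$. For $0<c<1$ put
\[
\gamma=c\gamma_0,\qquad w=e^{k\gamma}\chi v,\qquad \cM w=r\pa_rw+\tfrac{n-1}2w .
\]
A direct computation gives
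\begin{equation}\label{eq2_5}
(\Delta+k^2)w=\frac{2k\gamma'}{r}\cM w+Vw+g_1,\qquad V=k\gamma''-k^2\gamma'^2,
\end{equation}
where $g_1=g+e^{-ck}[\Delta,\chi]v$. By \eqref{eq2_2} and \eqref{eq2_4},
$\|g_1\|_{L^2}\le Ck(1+e^{-ck}\cN(u))$.

We integrate the identity
\[
2\re\big(\ov{\cM w}\,(\Delta+k^2)w\big)
=\operatorname{div}\big[2\re(\ov{\cM w}\,\nabla w)+(k^2|w|^2-|\nabla w|^2)(x-x_0)\big]-|\nabla w|^2-k^2|w|^2
\]
over $\Om\cap B_{r_1}(x_0)$. The contribution of $\pa D$ to the right side is
$-\int(x-x_0)\cdot\nu\,|\pa_\nu w|^2\le0$. On the sphere $r=r_1$ we have $w=v$. Since $v$ is radiating,
the contribution of this sphere is at most
\[
2kr_1\im\int_{r=r_1}\ov v\,\pa_rv\dd s=2kr_1\im\int_\Om\ov v\,g\dd x=2kr_1\im\int_\Om\ov w\,g\dd x .
\]
This bound is \cite[Lemma 2.1]{CWM}. In any dimension it follows by integrating the identity of \cite{ML}
for the multiplier $\cM-ikr$ over $r>r_1$.

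Now insert \eqref{eq2_5} on the left side. The first term contributes $\int4k\gamma'r^{-1}|\cM w|^2\ge0$.
An integration by parts shows that the second contributes $-\int(V+rV')|w|^2$, and $|V+rV'|\le k^2/2$
if $c$ is small. With norms in $L^2(\Om\cap B_{r_1}(x_0))$ we obtain
\[
\|\nabla w\|^2+\tfrac12k^2\|w\|^2\le2kr_1\|w\|\,\|g\|+2\|\cM w\|\,\|g_1\| .
\]
Thus $\|w\|\le C(1+e^{-ck}\cN(u))$. On $Q$ we have $w=u^s+(1-\zeta)u^i$, and the lemma follows.
\end{proof}

\section{The total field at large wave numbers}\label{sec3}
\setcounter{equation}{0}

In this section we consider sequences $k=k_l\to\infty$ and $D^l\to D$ in $\K$, together with incident waves of
one type whose directions tend to $d$ or whose sources tend to $z$. We put $h=1/k$ and omit the index $l$ on
functions. The limits of $a^-$ and $\phi^-$ are denoted by $a_0^-$ and $\phi_0^-$. They satisfy
\begin{equation}\label{eq3_1}
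\nabla\log|a_0^-|=-\tfrac12\Delta\phi_0^-\,\nabla\phi_0^-,\qquad\Delta\phi^-_0\ge0 .
\end{equation}

We recall some facts from semiclassical analysis; see \cite[Chapters 5, 8 and 12]{Zw} and \cite[Appendix E]{DZ}.
A sequence is $O(h^\infty)$ if it is $O(h^m)$ for every $m$. A sequence of functions is {\em negligible} if all
its derivatives are locally uniformly $O(h^\infty)$. Let $v$ be a sequence of distributions on an open set
$S$ which is locally $O(h^{-m})$ in $H^{-m}$ for some $m$. A point $(x_0,\xi_0)$ lies outside the wave front set
$\WF(v)$ if $\int\zeta ve^{-ik\xi\cdot x}\dd x=O(h^\infty)$, uniformly for $\xi$ near $\xi_0$, for some
$\zeta\in C_c^\infty(S)$ with $\zeta(x_0)\ne0$.

\begin{itemize}
\item[(F1)] A compact set disjoint from $\WF(v)$ has a neighbourhood $E$ such that
$\int v\,\ov b\,e^{-ik\Psi}\dd x=O(h^\infty)$, uniformly for $b$ and real $\Psi$ in bounded subsets of $C^\infty$ with
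$(x,\nabla\Psi(x))\in E$ on $\supp b$. If $b\to b_0$ and $\Psi\to\Psi_0$ in $C^\infty$, then $\WF(be^{ik\Psi})$ lies in the graph
of $\nabla\Psi_0$.
\item[(F2)] Let $g=(h^2\Delta+1)v$. Then $|\xi|=1$ on $\WF(v)\setminus\WF(g)$. A segment
$\{(x+\sigma\xi,\xi):\sigma\in I\}$ which misses $\WF(g)$ is either contained in $\WF(v)$ or disjoint from it.
If $g$ is negligible and $\WF(v)$ has no point over $x$, then $v$ is negligible near $x$.
\item[(F3)] If $v$ is bounded in $L^2_{\rm loc}(S)$, then a subsequence has a defect measure $\mu\ge0$ on $S\times\R^n$.
It is defined by $\langle a(x,hD)v,v\rangle\to\int a\dd\mu$ for $a\in C_c^\infty$, and it is supported in $\WF(v)$.
The measure of $be^{ik\Psi}$ is $|b_0|^2\dd x$, lifted to the graph of $\nabla\Psi_0$. If $h\nabla v$ is also bounded
in $L^2_{\rm loc}$, then for compactly supported smooth functions $\theta$ and real vector fields $Y$,
\[
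\int\theta|v|^2\dd x\to\int\theta\dd\mu,\qquad \int Y\cdot\im(\ov v\,h\nabla v)\dd x\to\int Y\cdot\xi\dd\mu .
\]
\end{itemize}

\subsection{Energy transport}

\begin{lemma}\label{lem3_1}
Let $v$ be a sequence of constant multiples of the scattered fields which is bounded in $L^2$ on compact subsets of
$\{|x|>R_0\}$. If $(x,\xi)\in\WF(v)$ and $|x|>R_0$, then $x\cdot\xi\ge0$.
\end{lemma}

\begin{proof}
Use \eqref{eq2_3} with $R_0<\rho<|x|$. Off the diagonal, $\Phi_k(x,y)$ equals $k^{(n-3)/2}e^{ik|x-y|}$ times an amplitude
which is bounded in $C^\infty$. By nonstationary phase, $\xi=(x-y)/|x-y|$ for some $y\in\ov{B_\rho}$. Hence $x\cdot\xi>0$.
\end{proof}

Unit vectors $\xi^\pm$ form a {\em reflected pair} at $x\in\pa D$ if $\xi^+-\xi^-=2\beta\nu(x)$ with
$\beta=\xi^+\cdot\nu(x)\ge0$. The following inequality is a form of the transport equation of G\'erard and
Leichtnam \cite{GL}. We give the proof because our domains vary.

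\begin{lemma}\label{lem3_2}
Let $S$ be open. Let $v$ solve the Helmholtz equation in $\Om^l\cap S$, vanish on $\pa D^l\cap S$, and be extended
by zero. Assume that $v$ is bounded in $L^2(S)$ and has the defect measure $\mu$. Then $\mu$ is supported in
$(\ov\Om\cap S)\times\Sph$. If $a(x,\xi)$ is real, smooth and compactly supported in $x\in S$, and
$a(x,\xi^+)\le a(x,\xi^-)$ for all reflected pairs, then
\[
\int\xi\cdot\nabla_xa\dd\mu\ge0 .
\]
\end{lemma}

\begin{proof}
By a partition of unity in $x$ we may work locally. Away from $\pa D$ the statement is standard and the integral is zero
\cite[Chapter 5]{Zw}. Near a point of $\pa D$ we use coordinates $(y,t)$, where $y$ is a local parameter on
$\pa D^l$ and $t$ is the signed distance, positive in $\Om^l$. These coordinates converge in $C^\infty$ to those of $D$.
Multiply $v$ by the square root of the Jacobian. Its defect measure is then $\mu$, written in the limiting
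canonical coordinates $(y,t,\eta,\tau)$, and
\[
Pv=0\quad\text{for }t>0,\qquad P=(hD_t)^2-T,\qquad D_t=-i\pa_t.
\]
Here $T$ is a symmetric semiclassical differential operator in $y$. Its principal symbol converges in $C^\infty$ to a
function $m(y,t,\eta)$, and $p=\tau^2-m$ is the function $|\xi|^2-1$.

Put $q=hD_tv|_{t=0+}$. Let $A=A_0+A_1hD_t$, where $A_0$ and $A_1$ act in $y$, depend smoothly on $t$, and are
compactly supported in the chart. Since $v=0$ for $t=0$, two integrations by parts give
\begin{equation}\label{eq3_2}
\big\langle\tfrac ih[P,A]v,v\big\rangle_{t>0}=-\langle A_1q,q\rangle_{t=0}.
\end{equation}
Take $A=\zeta^2hD_t$ with a cut-off function $\zeta$. By \eqref{eq2_2} the left side is bounded, so $q$ is bounded in
$L^2_{\rm loc}$. The extension by zero satisfies $Pv=-ihq\,\delta(t)$. By the trace inequality the right side is locally
$O(h^{1/2})$ in the semiclassical $H^{-1}$ norm. Hence $\mu$ is supported in $\{p=0,\ t\ge0\}$.

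By Whitney's theorem on even functions \cite{Wh}, there are smooth $\alpha_0,\alpha_1$, compactly supported in $(y,t)$, with
\[
a=\alpha_0(y,t,\eta,\tau^2)+\tau\,\alpha_1(y,t,\eta,\tau^2).
\]
Let $0\le\kappa\le1$ be smooth, with $\kappa=1$ on $[-1,\infty)$ and $\kappa=0$ on $(-\infty,-2]$. For $0<\eps<1$ put
$a_j=\alpha_j(y,t,\eta,m)\kappa(m/\eps)$. These functions have compact support in $(y,t,\eta)$, and
$a=a_0+a_1\tau$ on $\{p=0\}$. The hypothesis on $a$ gives $a_1\le0$ where $t=0$ and $m\ge0$.
Therefore $a_1\le C\eps$ for $t=0$, with $C$ independent of $\eps$.

Let $A_j$ be compactly supported quantizations of $a_j$. The sharp G\aa rding inequality gives
$\limsup\re\langle A_1q,q\rangle\le C\eps$. On the left side of \eqref{eq3_2} we expand the commutator and replace
$(hD_t)^2v$ by $Tv$. This gives
\[
\langle(B_0+B_1hD_t)v,v\rangle+O(h),
\]
where $B_0,B_1$ act in $y$ and have compactly supported symbols converging to functions $b_0,b_1$. On $\{p=0\}$ we have
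$b_0+b_1\tau=H_p(a_0+a_1\tau)=H_pa$, because the Hamilton field $H_p$ is tangent to this set.

The extensions by zero of $v$ and $hD_tv$ are locally bounded in $L^2$. So inserting a cut-off to $|hD_t|\le L$ in the
second factor changes the last expression by $O(1/L)$. Letting $l\to\infty$ and then $L\to\infty$, we see that it
tends to $\int H_pa\dd\mu$. Thus $\int H_pa\dd\mu\ge-C\eps$ for all $\eps$. Since $H_p=2\xi\cdot\nabla_x$, the lemma is proved.
\end{proof}

We call $D$ {\em nontrapping} if it has an escape function, that is, a real $a\in C^\infty(\ov{B_R}\times\Sph)$ with
\begin{equation}\label{eq3_3}
\xi\cdot\nabla_xa>0\quad\text{for }x\in\ov\Om\cap\ov{B_R},\qquad a(x,\xi^+)\ge a(x,\xi^-)\quad\text{for all reflected pairs.}
\end{equation}
Such a function increases along every billiard ray. It was introduced by Morawetz, Ralston and Strauss \cite{MRS}, who discuss its relation
to the absence of trapped rays. If $D$ is star-shaped with respect to $x_0$, then $a=(x-x_0)\cdot\xi$ satisfies \eqref{eq3_3}.
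The next proof follows the method of Burq \cite{Burq02}.

\begin{theorem}\label{thm3_3}
If every member of $\K$ is nontrapping, then there are $C$ and $k_1$ such that $\cN(u)\le C$ for all $k\ge k_1$, all $D\in\K$ and
all incident waves.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of the kind considered in this section with $\cN(u)\to\infty$. Let $\mu$ be a defect measure
of $u/\cN(u)$ in $B_R$, and fix $\rho\in(R_0,R)$. By \eqref{eq2_4}, $\cN(u)\le C(1+\|u\|_{L^2(B_\rho)})$. Hence $\mu$ has positive mass
over $\ov{B_\rho}$. Since $u^i/\cN(u)\to0$, Lemma \ref{lem3_1} shows that $x\cdot\xi\ge0$ on $\supp\mu$ for $|x|>R_0$.

Let $a$ be an escape function for the limit obstacle, and let $C_0>\max a$. Let $\theta\ge0$ be smooth and nonincreasing,
equal to $1$ on $[0,\rho]$ and to $0$ near $R$. Lemma \ref{lem3_2} applies to $\theta(|x|)(C_0-a)$ and gives
\[
\int\Big(-\theta\,\xi\cdot\nabla_xa+\theta'\,\frac{x\cdot\xi}{|x|}\,(C_0-a)\Big)\dd\mu\ge0 .
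\]
On $\supp\mu$ the integrand is nonpositive, and it is negative over $\ov{B_\rho}$. This is a contradiction.
\end{proof}

\subsection{Reflection at an illuminated point}

Let $x_*\in\pa D$ and put
\[
\xi^-=\nabla\phi_0^-(x_*),\qquad\beta=-\xi^-\cdot\nu(x_*),\qquad\xi^+=\xi^-+2\beta\nu(x_*).
\]
Assume that $\beta>0$. Choose Cartesian coordinates $(x',x_n)$ in which $x_*=0$ and $\nu(x_*)=e_n$, so that
$\xi^\pm=(\xi',\pm\beta)$. Near $x_*$ the set $\Om^l$ is given by $x_n>f^l(x')$, and $f^l\to f$ in $C^\infty$.
We regard functions on $\pa D^l$ as functions of $x'$.

Since $\xi^+$ is transversal to $\pa D$, the eikonal and transport equations with data on $\pa D^l$ can be solved in
a full neighbourhood of $x_*$ that does not depend on $l$. Borel summation then gives the {\em reflected wave}
$U=a^+e^{ik\phi^+}$, for which
\begin{equation}\label{eq3_4}
(\Delta+k^2)U\ \text{ is negligible},\qquad \phi^+=\phi^-\ \text{ and }\ a^+=-a^-\ \text{ on }\pa D^l .
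\end{equation}
The functions $a^+,\phi^+$ converge in $C^\infty$ to limits $a_0^+,\phi_0^+$ with $a_0^+\neq0$ and
\begin{equation}\label{eq3_5}
|\nabla\phi_0^+|=1,\qquad\nabla\phi_0^+\cdot\nabla\log|a_0^+|=-\tfrac12\Delta\phi_0^+,\qquad
\nabla\phi_0^+(x_*+\sigma\xi^+)=\xi^+ .
\end{equation}
The next lemma is a uniform version of the classical law of transversal reflection \cite[Section 24.2]{Ho}.
It makes no assumption on waves arriving from other directions.

\begin{lemma}\label{lem3_4}
Assume that $u$ is bounded in $L^2$ near $x_*$, and that $(x_*-\sigma\xi^-,\xi^-)\notin\WF(u^s)$ for all small $\sigma>0$. Then
\begin{itemize}
\item[(i)] $(0,\xi')\in\WF(\pa_\nu u|_{\pa D^l})$;
\item[(ii)] $(x_*+\sigma\xi^+,\xi^+)\notin\WF(u^s-U)$ for all small $\sigma>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Near $x_*$ let $v=u^s-U$ in $\Om^l$ and $v=0$ in $D^l$. Then $v$ vanishes on $\pa D^l$. With $q=\pa_\nu v$ we have
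\begin{equation}\label{eq3_6}
(h^2\Delta+1)v=h^2q\,\delta_{\pa D^l}+O_{L^\infty}(h^\infty).
\end{equation}
By \eqref{eq2_2}, $q$ is bounded by a power of $k$. The hypothesis and (F1) show that
$(x_*-\sigma\xi^-,\xi^-)\notin\WF(v)$ for small $\sigma>0$.

We claim that $(0,\xi')\notin\WF(q)$. Fix a small $t_0>0$ and a function $\kappa\in C_c^\infty(-t_0,t_0)$ equal to $1$ on
$[-t_0/2,t_0/2]$. Let $\zeta(x')$ be a cut-off function with $\zeta(0)=1$, and let $J=(1+|\nabla f^l|^2)^{1/2}$.
For $\eta$ near $\xi'$, the construction above gives $W_\eta=be^{ik\Psi}$ such that $(\Delta+k^2)W_\eta$ is negligible,
$\nabla\Psi$ is close to $\xi^-$, and
\[
W_\eta=\zeta J^{-1}e^{ik\eta\cdot x'}\quad\text{on }\pa D^l .
\]
The amplitude $b$ is supported in the tube of rays through $\supp\zeta$, and all bounds are uniform in $\eta$.
Testing \eqref{eq3_6} with $\kappa(x_n)W_\eta$, we get
\[
h^2\int\zeta q\,e^{-ik\eta\cdot x'}\dd x'=\int v\,\ov{[h^2\Delta,\kappa]W_\eta}\dd x+O(h^\infty).
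\]
The commutator is supported in two pieces of the tube. The piece with $x_n<0$ lies in $D^l$, where $v=0$.
On the other piece, $(x,\nabla\Psi)$ is as close as we wish to a compact part of the incoming ray, provided that
$\supp\zeta$ and $|\eta-\xi'|$ are small. By (F1) the right side is $O(h^\infty)$, which proves the claim.

On $\pa D^l$ we have $\pa_\nu u-q=\pa_\nu(u^i+U)=ik\,b\,e^{ik\phi^-}$, with a new amplitude $b$ that converges in $C^\infty$.
Its limit at $0$ is $-2\beta a_0^-(x_*)\ne0$, and the gradient of the phase at $0$ tends to $\xi'$. So $(0,\xi')$ belongs to the
wave front set of this function, and (i) follows.

For $\xi$ near $\xi^+$ and $x'$ near $0$, the gradient of $\xi\cdot(x',f^l(x'))$ is close to $\xi'$. By the claim and (F1),
$(x_*,\xi^+)\notin\WF(q\,\delta_{\pa D^l})$. Thus the segment $(x_*+\sigma\xi^+,\xi^+)$, with $|\sigma|$ small, misses the wave front set of
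the right side of \eqref{eq3_6}. For $\sigma<0$ it lies over $D$, where $v=0$. Now (F2) gives (ii).
\end{proof}

\begin{lemma}\label{lem3_5}
If the Hessian $\nabla^2f(0)$ is negative definite, then $\pa_n\log|a_0^+/a_0^-|<0$ at $x_*$.
\end{lemma}

\begin{proof}
All derivatives below are taken at $x_*$. The function $\phi_0^+-\phi_0^-$ vanishes on $\pa D$ and has normal derivative $2\beta$.
Its Hessian on the tangent plane is therefore $-2\beta\nabla^2f(0)$, which is positive definite. Let $\mathcal R$ be the reflection in that plane, and put
\[
Q=\nabla^2\phi_0^+-\mathcal R(\nabla^2\phi_0^-)\mathcal R .
\]
The eikonal equations give $(\nabla^2\phi_0^\pm)\xi^\pm=0$, so $Q\xi^+=0$. Since $Q$ is symmetric and positive definite on a
hyperplane transversal to $\xi^+$, its trace is positive. Hence $\Delta\phi_0^+>\Delta\phi_0^-$.

The function $\Lambda=\log|a_0^+/a_0^-|$ vanishes on $\pa D$. By \eqref{eq3_1} and \eqref{eq3_5},
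\[
\beta\,\pa_n\Lambda=\xi^+\cdot\nabla\Lambda=-\tfrac12\Delta\phi_0^++\tfrac12(\xi^+\cdot\xi^-)\Delta\phi_0^-
\le-\tfrac12(\Delta\phi_0^+-\Delta\phi_0^-)<0 .\qedhere
\]
\end{proof}

\section{Obstacles with a common piece of boundary}\label{sec4}
\setcounter{equation}{0}

In this section $k>0$ is arbitrary. Let $D_1,D_2$ be two obstacles, and let $u_1,u_2$ be their total fields for the
same incident wave. Denote by $G$ the unbounded component of $\Om_1\cap\Om_2$. If $u_1^\infty=u_2^\infty$, then
Rellich's lemma and analyticity give
\begin{equation}\label{eq4_1}
u_1^s=u_2^s\quad\text{in }G .
\end{equation}

\begin{lemma}\label{lem4_1}
Let $N=N'\times(-t_0,t_0)$ be an open cylinder in which $\Om_j$ is given by $x_n>f_j(x')$, with $|f_j|<t_0$.
Assume that $u_1=u_2$ in $\Om_1\cap\Om_2\cap N$ and that $|\pa_n^2u_j|\le L$ in $\Om_j\cap N$ for $j=1,2$. Then
$p(x')=\pa_nu_1(x',f_1(x'))$ satisfies
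\[
|p|\le L\,|f_1-f_2|
\]
on the closure in $N'$ of the set $\{f_1\ne f_2\}$.
\end{lemma}

\begin{proof}
If $f_1(x')<f_2(x')$, then $u_1(x',\cdot)$ vanishes at both ends of the interval $[f_1(x'),f_2(x')]$, and its derivative at the lower end
is $p(x')$. If $f_2(x')<f_1(x')$, then $u_2(x',\cdot)$ vanishes at both ends of $[f_2(x'),f_1(x')]$, and its derivative at the
upper end is $p(x')$. In both cases Taylor's formula gives the inequality. It extends to the closure by continuity.
\end{proof}

\begin{theorem}\label{thm4_2}
Assume that $u_1^\infty=u_2^\infty$. If $D_1$ and $D_2$ coincide in a neighbourhood of one point of $\pa G$, then $D_1=D_2$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of points of $\pa G$ near which $D_1$ and $D_2$ coincide. It is a nonempty open subset of $\pa D_1$.
We show that it is closed.

Let $x_*\in\ov\Sigma$. Then $x_*$ lies on both boundaries, and the two normals agree there. Take $x_*=0$ and a small cylinder $N$
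in which both boundaries are graphs, with $N'$ a ball about $0$. The set $\{x_n>\max(f_1,f_2)\}\cap N$ is connected and meets $G$, so it lies in $G$.
Thus Lemma \ref{lem4_1} applies, and $\Sigma\cap N$ is the graph over the interior $\Sigma'$ of the set $\{f_1=f_2\}$.

Suppose that $0\notin\Sigma'$. Then there is a point $y'$, as close to $0$ as we wish, with $f_1(y')\ne f_2(y')$.
Let $B'\Subset N'$ be the open ball with centre $y'$ and radius $\operatorname{dist}(y',\Sigma')$, which lies in $(0,|y'|]$.
Since $B'$ misses $\Sigma'$, it is contained in the closure of $\{f_1\ne f_2\}$. Its boundary contains a point
$w'\in\ov{\Sigma'}$, and $f_1-f_2$ vanishes to infinite order at $w'$. By Lemma \ref{lem4_1},
\[
p(x')=O(|x'-w'|^m)\quad\text{for }x'\in B'\text{ and every }m .
\]
The ball $B'$ contains a truncated open cone with vertex $w'$, and $p$ is smooth. Hence the Taylor series of $p$ at $w'$ is zero.

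Both Cauchy data of $u_1$ on $\pa D_1$ now vanish to infinite order at $(w',f_1(w'))$. By the Helmholtz equation, so does $u_1$.
Extend $u_1$ as an odd function of the signed distance to $\pa D_1$. The extension solves an elliptic equation in
divergence form with Lipschitz coefficients, so it has the strong unique continuation property \cite{AKS,GaL}.
Therefore $u_1$ vanishes on an open subset of $\Om_1$, and hence identically. This is impossible, because $|u_1|\to1$ at infinity
for a plane wave, and $u_1$ is singular at $z$ for a point source.

So $\Sigma$ is closed. Since $\pa D_1$ is connected, $\Sigma=\pa D_1$. Then $\pa D_1$ is open and closed in the connected set $\pa D_2$,
and $D_1=D_2$.
\end{proof}

\begin{remark}
The proof uses only \eqref{eq4_1}, the equation near the obstacles, and the fact that $u_1$ does not vanish on an open set.
It therefore also applies to a sound-soft obstacle buried under a known interface, as in \cite{LuZ}, whenever the direct problem is solvable
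and the two fields agree above the interface.
\end{remark}

\section{The inverse scattering problem}\label{sec5}
\setcounter{equation}{0}

We now turn to the following problem.

\medskip
{\bf Inverse scattering problem (ISP):} Given one wave number $k$, one incident wave \eqref{eq2_1} and the
far-field pattern $u^\infty$, determine the obstacle $D\in\K$.
\medskip

We first treat an arbitrary compact family, in which trapping is allowed.

\begin{theorem}\label{thm5_1}
Let $\K$ be a compact family of obstacles. There are $k_0,\eps>0$ with the following property. Let $k\ge k_0$ and
$D_1,D_2\in\K$, and suppose that $u_1^\infty=u_2^\infty$ for one incident wave. If
\[
\cN(u_1)\le e^{\eps k}\quad\text{and}\quad\cN(u_2)\le e^{\eps k},
\]
then $D_1=D_2$.
\end{theorem}

\begin{proof}
Suppose that the theorem is false. Then there are wave numbers $k_l\ge l$, obstacles $D_1^l\ne D_2^l$ in $\K$ and incident waves such that
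\begin{equation}\label{eq5_1}
u_1^\infty=u_2^\infty,\qquad\cN(u_j)\le e^{k_l/l},\quad j=1,2 .
\end{equation}
After passing to a subsequence we are in the setting of Section \ref{sec3}, with $D_j^l\to D_j$. The limits $D_1$ and $D_2$ may be equal.
Let $K$ be the convex hull of $\ov{D_1}\cup\ov{D_2}$, and let $G^l$ be the unbounded component of $\Om_1^l\cap\Om_2^l$.
Statements that involve $l$ are meant for large $l$.

\medskip
{\bf Step 1.} We choose a slab in which both fields are bounded.

For a plane wave, $d$ is the limiting direction. For a point source we put $d=-z/|z|$. Fix a unit vector $e\perp d$ and define
\[
\begin{array}{llll}
\lambda=1,&\omega=x\cdot e,&X=e&\text{for a plane wave},\\[2pt]
\lambda=(x-z)\cdot d,\quad&\omega=(x\cdot e)/\lambda,\quad&X=\lambda e-(x\cdot e)d\quad&\text{for a point source}.
\end{array}
\]
In both cases we have, for $x\in\ov{B_R}$ and all $\xi$,
\begin{equation}\label{eq5_2}
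\lambda>0,\qquad\nabla\omega=\lambda^{-2}X,\qquad X\cdot\nabla\phi_0^-=0,\qquad\xi\cdot\nabla_x(X\cdot\xi)=0 .
\end{equation}
Let $\omega_0=\max_K\omega$. The level set $\{\omega=\omega_0\}$ lies in a hyperplane $\Pi$ which supports $K$ and contains $z$.
Let $e_*$ be the unit normal of $\Pi$ pointing away from $K$, and let $H$ be the signed distance to $\Pi$, so that $H\le0$ on $K$.
On $\Pi\cap\ov{B_R}$ the field $X$ is a positive multiple of $e_*$.

We have $\nu=e_*$ on $\pa D_j\cap\Pi$. So there is $\delta_1>0$ such that
\begin{equation}\label{eq5_3}
\nu\cdot e_*>\tfrac12\quad\text{and}\quad\nu\cdot X>0\quad\text{at all points of $\pa D_j$ and $\pa D_j^l$ with }H\ge-2\delta_1 .
\end{equation}
Choose a ball $B=B_\rho(x_0)\subset\{H<-\delta_1\}$ that contains $\ov{B_R}\cap\{H\le-2\delta_1\}$, and is so large that
the unit vector $(x-x_0)/|x-x_0|$ differs from $e_*$ by less than $1/2$ on $B_R$. Then $(x-x_0)\cdot\nu>0$ on $\pa D_j^l\setminus B$.
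Finally, choose $\delta>0$ so small that
\[
S:=\{x\in B_R:\omega(x)>\omega_0-\delta\}\subset\{H>-\delta_1/2\}.
\]

Apply Lemma \ref{lem2_1} once with the ball $B$ and once with $B_{R_0}$. By \eqref{eq5_1}, $u_j$ is bounded in $L^2(S)$, and $u_j^s$ is bounded in $L^2$ on
compact subsets of $\{|x|>R_0\}$. In particular, Lemma \ref{lem3_1} applies to $u_j^s$.

By \eqref{eq5_3}, a half-line in the direction $e_*$ that starts in $S\setminus(D_1^l\cup D_2^l)$ never meets either obstacle again. Hence
\begin{equation}\label{eq5_4}
S\cap\Om_1^l\cap\Om_2^l\subset G^l,\qquad S\setminus(D_1^l\cup D_2^l)\subset\ov{G^l}.
\end{equation}
Put $w=u_1-u_2$. Passing to a further subsequence, let $\mu_1,\mu_2$ and $\mu_w$ be the defect measures of $u_1,u_2$ and $w$ in $S$.

\medskip
{\bf Step 2.} We show that $X\cdot\xi\ge0$ on $\supp\mu_j$.

Fix $0<\delta'<\delta$ and $R_0<\rho_1<R$, and choose three smooth nonnegative functions as follows.
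The function $\theta$ is nonincreasing, equals $1$ on $[0,\rho_1]$ and vanishes near $R$. The function $\chi$ vanishes on
$(-\infty,\omega_0-\delta']$ and has positive derivative elsewhere. The function $\psi$ is nonincreasing, positive on $(-\infty,0)$ and zero on $[0,\infty)$. Put
\[
a(x,\xi)=\theta(|x|)\,\chi(\omega(x))\,\psi(X\cdot\xi).
\]
For a reflected pair over $S$ we have $X\cdot\xi^+-X\cdot\xi^-=2\beta X\cdot\nu\ge0$ by \eqref{eq5_3}. So Lemma \ref{lem3_2} applies to $a$.
Using \eqref{eq5_2} we get
\[
\int\Big(\theta\chi'\lambda^{-2}\,X\cdot\xi+\theta'\chi\,\frac{x\cdot\xi}{|x|}\Big)\,\psi(X\cdot\xi)\dd\mu_j\ge0 .
\]
The first term of the integrand is nonpositive. Consider a point of $\supp\mu_j$ at which $\theta'\ne0$ and $X\cdot\xi<0$.
By \eqref{eq5_2} it does not belong to $\WF(u^i)$. So it belongs to $\WF(u_j^s)$, and $x\cdot\xi\ge0$ by Lemma \ref{lem3_1}.
Thus the second term is nonpositive as well, and $\mu_j$ vanishes on the set where $\theta\chi'>0$ and $X\cdot\xi<0$.
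The claim follows because $\delta'$ and $\rho_1$ are arbitrary.

\medskip
{\bf Step 3.} We prove that
\begin{equation}\label{eq5_5}
X\cdot\xi=0\quad\text{on }\supp\mu_w .
\end{equation}

The function $w$ is Lipschitz continuous in $B_R$ and vanishes for $|x|\ge R_0$. It also vanishes on $\pa D_1^l\cap S$.
Indeed, $u_1=0$ there, and $u_2=0$ either because the point lies in $\ov{D_2^l}$, or by \eqref{eq4_1} and \eqref{eq5_4}.
In the same way $w=0$ on $\pa D_2^l\cap S$. With $\chi$ as in Step 2, the function $\chi(\omega)w$ has compact support in $S$.
It is therefore an admissible test function for the Dirichlet problems in both $\Om_1^l$ and $\Om_2^l$. Subtracting the two weak formulations gives
\[
\int\Big(\nabla w\cdot\nabla\big(\chi(\omega)\ov w\big)-k^2\chi(\omega)|w|^2\Big)\dd x=0 .
\]
We take the imaginary part and multiply by $h$:
\[
\int\chi'(\omega)\lambda^{-2}\,X\cdot\im(\ov w\,h\nabla w)\dd x=0 .
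\]
By \eqref{eq2_2} and (F3), it follows that $\int\chi'(\omega)\lambda^{-2}X\cdot\xi\dd\mu_w=0$. Since $\mu_w\le2\mu_1+2\mu_2$, Step 2 shows that the
integrand is nonnegative on $\supp\mu_w$. As $\delta'$ is arbitrary, \eqref{eq5_5} holds.

\medskip
{\bf Step 4.} We find an illuminated point of positive curvature that lies on both $\pa D_1$ and $\pa D_2$.

On $K$ we have $e_*\cdot\nabla\phi_0^-\le0$ and $d\cdot\nabla\phi_0^->0$. Hence the open set of unit vectors $\nu_*$ with $\nu_*\cdot\nabla\phi_0^-<0$ on $K$
contains $e_*$ in its closure. By Sard's theorem we can choose $\nu_*$ in this set, as close to $e_*$ as we wish, so that it is a regular value of
the Gauss maps of both $\pa D_1$ and $\pa D_2$. Let $x_*$ be a point where $x\cdot\nu_*$ attains its maximum over $\ov{D_1}\cup\ov{D_2}$.
If $\nu_*$ is close enough to $e_*$, then $x_*\in S$.

Suppose that $x_*\in\ov{D_j}$, which is true for at least one $j$. Then $x_*\in\pa D_j$ and $\nu(x_*)=\nu_*$. In the coordinates of Section \ref{sec3},
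the Hessian $\nabla^2f_j(0)$ is negative semidefinite and nonsingular, so it is negative definite. We also have $\beta=-\xi^-\cdot\nu_*>0$.
By \eqref{eq5_2} and \eqref{eq5_3},
\begin{equation}\label{eq5_6}
X(x_*+\sigma\xi^+)\cdot\xi^+=X(x_*)\cdot\xi^+=2\beta X(x_*)\cdot\nu_*>0\quad\text{for small }|\sigma| .
\end{equation}

The points $x_*-\sigma\xi^-$ and $x_*+\sigma\xi^+$ lie outside $K$ for $\sigma>0$. The function $\omega$ is constant on the first of these
half-lines, which therefore stays in $S$ until it leaves $B_R$. It reaches a point $x\in S$ with $|x|>R_0$ and $x\cdot\xi^-<0$.
By Lemma \ref{lem3_1}, $(x,\xi^-)\notin\WF(u_j^s)$. By (F2) the same is true all the way back to $x_*$, the point $x_*$ itself being excluded.
So Lemma \ref{lem3_4} applies to $D_j$. Let $U_j$ be the reflected wave of $D_j^l$. By \eqref{eq4_1} and \eqref{eq5_4}, $u_1^s=u_2^s$ near the outgoing half-line. Thus
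\begin{equation}\label{eq5_7}
(x_*+\sigma\xi^+,\xi^+)\notin\WF(u_1^s-U_j)\quad\text{and}\quad(x_*+\sigma\xi^+,\xi^+)\notin\WF(u_2^s-U_j)
\end{equation}
for all small $\sigma>0$.

Assume that $x_*$ lies on only one boundary, say $x_*\in\pa D_2\setminus\ov{D_1}$. Then $(\Delta+k^2)(u_1^s-U_2)$ is negligible in a full neighbourhood of $x_*$.
By (F2), the first statement in \eqref{eq5_7}, with $j=2$, also holds for small $\sigma<0$. For such $\sigma$ the point $x=x_*+\sigma\xi^+$ lies in $D_2\cap\Om_1$, and near it
\[
w=u_1=U_2+u^i+(u_1^s-U_2).
\]
The last two terms have no wave front set at $(x,\xi^+)$. So near this point $\mu_w$ equals the defect measure of $U_2$, and
$(x,\xi^+)\in\supp\mu_w$ by (F3) and \eqref{eq3_5}. This contradicts \eqref{eq5_5} and \eqref{eq5_6}. Hence $x_*\in\pa D_1\cap\pa D_2$.

\medskip
{\bf Step 5.} We compare the two boundaries near $x_*$.

Now \eqref{eq5_7} holds for $j=1$ and for $j=2$. Therefore $(x_*+\sigma\xi^+,\xi^+)\notin\WF(U_1-U_2)$ for small $\sigma>0$, and by (F2) also for $\sigma=0$.
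By (F1), the set $\WF(U_1-U_2)$ has no other point over $x_*$. Using (F2) once more, we conclude that $U_1-U_2$ is negligible near $x_*$.

Consider the function $\Lambda=\log|U_1/u^i|$. By \eqref{eq3_4} it vanishes on $\pa D_1^l$. Since $U_2=-u^i$ on $\pa D_2^l$, it is $O(h^\infty)$ on $\pa D_2^l$ near $x_*$.
By Lemma \ref{lem3_5}, $\pa_n\Lambda\le-c<0$ in a fixed neighbourhood of $x_*$. The mean value theorem gives
\begin{equation}\label{eq5_8}
f_1^l-f_2^l=O(h^\infty)\quad\text{uniformly in a fixed ball $N'$ about }0 .
\end{equation}
We take $N'$ so small that both graphs over it lie in a cylinder $N\Subset S$ as in Lemma \ref{lem4_1}.

If $f_1^l=f_2^l$ on an open subset of $N'$, then the common piece of boundary lies in $\pa G^l$ by \eqref{eq5_4}.
Theorem \ref{thm4_2} would then give $D_1^l=D_2^l$, contrary to our assumption. So $\{f_1^l\ne f_2^l\}$ is dense in $N'$, and the inequality of Lemma \ref{lem4_1} holds on all of $N'$.
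By \eqref{eq2_2} and Sobolev's embedding, the constant $L$ there is at most a fixed power of $k$. Together with \eqref{eq5_8}, this shows that
$\pa_\nu u_1=O(h^\infty)$ uniformly on $\pa D_1^l\cap N$. This contradicts Lemma \ref{lem3_4}(i), and the theorem is proved.
\end{proof}

For nontrapping obstacles the bound on the fields holds automatically.

\begin{theorem}\label{thm5_2}
Let $\K$ be a compact family of nontrapping obstacles in $\R^n$, $n\ge2$. There is $k_0$ such that the following holds for every $k\ge k_0$ and every
plane wave or point source \eqref{eq2_1}. If $D_1,D_2\in\K$ and $u_1^\infty=u_2^\infty$, then $D_1=D_2$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm3_3}, $\cN(u_j)\le C\le e^{\eps k}$ for large $k$. Apply Theorem \ref{thm5_1}.
\end{proof}

\begin{corollary}\label{cor5_3}
Let $A_0,A_1,\dots$ be positive numbers. Consider all star-shaped obstacles
\[
D=\{x_0+r\vartheta:\ \vartheta\in\Sph,\ 0\le r<\varrho(\vartheta)\}
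\]
with $|x_0|\le A_0$, $\varrho\ge1/A_0$ and $\|\varrho\|_{C^m(\Sph)}\le A_m$ for all $m$. There is $k_0$, depending only on $n$ and these numbers, such that
the far-field pattern of any one plane wave with $k\ge k_0$ determines $D$ in this class.
\end{corollary}

\begin{proof}
The class is compact by the Arzel\`a--Ascoli theorem, and $(x-x_0)\cdot\xi$ is an escape function for $D$.
\end{proof}

\begin{remark}
The far-field pattern may be replaced by the values of $u^s$ on an open subset of a hyperplane that does not meet $\ov{B_{R_0}}$.
In two dimensions this is a line segment, as in \cite{LuZ}. Indeed, if $u_1^s-u_2^s$ vanishes on such a set, then by analyticity it vanishes on the whole hyperplane.
Its odd extension from the side that contains no obstacle is an entire radiating solution, and so it is zero.
\end{remark}

\begin{remark}
Uniqueness also holds when $k^2$ is below the first Dirichlet eigenvalue of $B_{R_0}$, by the argument of \cite{CS}.
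For a compact nontrapping family, Schiffer's problem is thus reduced to a compact interval of positive wave numbers.
For a fixed obstacle with trapping, one always has $\cN(u)\le e^{Ck}$ for large $k$ \cite{Burq98}. So, apart from the value of $\eps$, the only case that Theorem \ref{thm5_1} leaves
out is the strongest growth that can occur. We do not know whether uniqueness can fail in either of these two situations.
\end{remark}

\end{document}
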